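# Multi-Qudit Clifford+T Circuits Have a Finite Complete Rule Set Exactly at the Regular Primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the prime dimensions $p$ in which ancilla-free Clifford+T circuits on three or more qudits have a finite complete set of rewrite rules. Such a set exists if and only if $p$ is regular in the sense of Kummer. For odd regular $p$, rules on seven qudits suffice. For irregular $p$, starting with $p=37$, every complete rule set contains a rule on exactly $n$ qudits for each $n\ge 8$. The same criterion holds for the prime-power Clifford-cyclotomic gate sets, and for Clifford+Toffoli and Clifford+CS when $p\geq5$. We prove it by computing the group of circuit identities that do not follow from identities of bounded width. This group is a quotient of $K_2$ of a ring of real cyclotomic integers.

## 1 Introduction

Rewrite rules are the basic tool for optimizing and verifying quantum circuits. A rule set is *complete* if it connects any two circuits with the same matrix. For Clifford circuits, finite complete rule sets were found by Selinger for qubits [24], by Li, Mosca, Ross, van de Wetering and Zhao for qutrits [19], and recently in all odd prime dimensions [2]. Universal computation requires a further gate, usually the $T$ gate, and the groups involved then become infinite.

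Here we ask whether finitely many rules still suffice once this gate is added. The answer depends on the arithmetic of the dimension. A prime $p$ is *regular* if it does not divide the class number of $\mathbb Q(e^{2\pi i/p})$. There are infinitely many irregular primes, the first being $37$, $59$ and $67$. For ancilla-free Clifford+T circuits on at least three qudits of dimension $p$, Theorem 4.4 gives the following.

- If $p$ is regular, a finite rule set is complete. Its rules use at most $7$ wires when $p$ is odd, and at most $10$ when $p=2$.
- If $p$ is irregular, no rule set of bounded width is complete. The number of rules needed at each width $n\ge8$ is exactly the $p$-rank of the minus part of the class group. For $p=37$ it is one.
- For every $p$, a finite rule set is complete if derivations may use a fixed number of extra idle wires.

For qubits and qutrits, completeness also holds on fewer than three wires.

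The Clifford+T fragment of the qubit ZX-calculus has a complete axiomatization [18], but its derivations leave the class of unitary circuits. For circuits, Bian and Selinger treated two qubits [3]. Delorme [14] shows that a four-qubit rule is necessary and asks whether rules of unbounded width are. Clément [9] gave a complete theory for the finite gate set Real-Clifford+CH, with one equation for every number of qubits. Circuits with arbitrary rotation angles have a complete theory [11], as do their qudit analogues when control is a primitive [4]. Clément, Delorme and Perdrix [10] proved that ordinary circuits with arbitrary angles need rules of unbounded width. Their argument tracks a logarithm of the determinant and uses arbitrarily small angles, so it does not give such a result for Clifford+T. Our lower bound has a similar shape, with an invariant from $K_2$ in place of the determinant.

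Our proof does not use a normal form. We first show that an identity which cannot be derived from narrow rules must be central in the group that those rules present. Such identities are therefore measured by a Schur multiplier. Adding a wire repeats a matrix $p$ times along the diagonal, which multiplies its classes in the multiplier by $p$. So narrow rules suffice exactly when the multiplier vanishes modulo $p$.

The other half of the work is to compute this multiplier. Deaconu's exact synthesis theorem [13] identifies the circuit groups with unitary groups of positive definite forms over a cyclotomic ring. Hermitian $K$-theory describes unitary groups of hyperbolic forms, so we compare the two. For homological stability we follow Collinet's use of strong approximation [12]. Comparing definite and indefinite groups through configurations of vectors goes back, for Lie groups, to Sah [22] and to Bökstedt, Brun and Dupont [5].

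Section 2 fixes the gate sets and the notion of derivation. Section 3 states three properties of the unitary groups, which are proved in the appendices. Section 4 proves the main theorem, and Section 5 lists open questions.

## 2 Preliminaries

Fix a prime $p$ and a power $q=p^k\ge5$. Put
$$\zeta=e^{2\pi i/q},\qquad E=\mathbb Q(\zeta),\qquad F=E\cap\mathbb R,\qquad r=[F:\mathbb Q],\qquad R=\mathbb Z[\zeta,1/p].$$
The field $E$ has one prime above $p$, generated by $1-\zeta$, and $E/F$ is unramified at all other finite primes. By Kronecker's theorem, the elements $u\in R$ with $u\bar u=1$ are the numbers $\pm\zeta^j$. The element $\theta=1/(1-\zeta)$ lies in $R$ and satisfies $\theta+\bar\theta=1$.

We write $\mathrm{SU}_N$ for the group of $N\times N$ unitary matrices over $R$ with determinant one. For a set $B$ of basis labels, $\mathrm{SU}(B)$ is the subgroup fixing every basis vector outside $B$.

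### 2.1 Gate Sets and Circuits

A *gate set* is a finite set of unitaries on qudits of dimension $p$. An *$n$-wire circuit* is a word in these gates and their inverses, each placed on an ordered tuple of distinct wires. The matrices of $n$-wire circuits form a group $G_n$.

**Definition 2.1.** A gate set is *full over $R$ from width $n_*$* if its gates have entries in $R$, it contains the scalar $-1$, and $\mathrm{SU}_{p^n}\subseteq G_n$ for all $n\ge n_*$.

We normalize the global phases of Clifford gates as in [13]. For odd $p$, for example, the Hadamard gate is divided by a Gauss sum.

**Theorem 2.2** (Deaconu [13, Theorem 1.1, Corollary 7.3, Propositions 6.4 and 6.6]).

1. Let $k\ge3$ if $p=2$, and $k\ge2$ otherwise. The *Clifford-cyclotomic* gate set, consisting of the Clifford gates and $|x\rangle\mapsto\zeta^x|x\rangle$, is full over $R$ from width $2$. Its circuits have determinant $1$ on $k+1$ wires if $p=2$, and $\pm1$ on $k$ wires if $p$ is odd.
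2. Let $q=p\ge5$. The Clifford gates together with any one of the cubic phase gate $|x\rangle\mapsto\zeta^{x^3}|x\rangle$, the Toffoli gate and the CS gate are full over $R$ from width $3$.
3. The group $\mathrm{SU}_4$ is perfect, and its coordinate copies generate $\mathrm{SU}_N$. Hence $\mathrm{SU}_N$ is perfect for $N\ge4$.

As usual, *Clifford+T* means case 1 with $q=8$ for qubits and $q=9$ for qutrits, and case 2 with the cubic phase gate for $p\ge5$.

From now on, fix a full gate set. Padding a gate with an idle wire raises its determinant to the power $p$. We can therefore choose $c\ge\max(n_*,2)$ such that every gate acts on at most $c$ wires and, padded to $c$ wires, has determinant $\pm1$ if $p$ is odd and $1$ if $p=2$. Let $t$ be the least integer with $t\ge c+1$ and $p^{t-2}\ge11$, and put
$$w_0=t+c.$$

| Gate set | $c$ | $t$ | $w_0$ |
|---|---|---|---|
| Qubit Clifford+T | 4 | 6 | 10 |
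| Qutrit Clifford+T | 2 | 5 | 7 |
| Clifford+T, Clifford+Toffoli or Clifford+CS, $p\ge5$ | 3 | 4 | 7 |

### 2.2 Rewrite Rules

A *rule of width $v$* is a pair of $v$-wire circuits with the same matrix. It is applied by placing it on any $v$ distinct wires and replacing a subword equal to one side by the other side. The *structural rules* are always available. They cancel a gate with its inverse, commute gates on disjoint wires, and slide gates through SWAP if SWAP is a primitive. They are finite in number and have width at most $2c$.

**Definition 2.3.** A rule set is *complete* if, for every $n\ge n_*$, it connects any two $n$-wire circuits with the same matrix.

**Definition 2.4.** For $n\ge w\ge w_0$, let $\Gamma_n^w$ be the group of $n$-wire circuits modulo *all* rules of width at most $w$. The *defect group* is
$$D(n,w)=\ker(\Gamma_n^w\to G_n).$$

Thus $D(n,w)$ is trivial exactly when rules of width at most $w$ prove every $n$-wire identity.

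### 2.3 Central Extensions

Homology has integer coefficients unless others are shown. A central extension $1\to Z\to P\to G\to1$ has a *transgression* $\tau:H_2(G)\to Z$, which is natural for maps of extensions. We use two standard facts [7, 27].

- **(E1)** If $P$ is perfect, then $0\to H_2(P)\to H_2(G)\xrightarrow{\tau}Z\to0$ is exact.
- **(E2)** If $G$ is perfect, the extension splits if and only if $\tau=0$, and a splitting is unique. Every surjection $H_2(G)\to Z$ is the transgression of some central extension.

## 3 The Special Unitary Groups over $R$

**Intuitions.** In high dimension, any few vectors of $R^N$ have a common orthogonal unit vector in $R^N$. This lets us contract loops and spheres in the complex of orthonormal tuples. As a result, the relations of $\mathrm{SU}_N$ involve only a bounded number of basis states, and $H_2(\mathrm{SU}_N)$ does not depend on $N$.

Few basis states does not mean few wires: an operator that moves only a few basis states is controlled by nearly every wire. Section 4 shows that $H_2$ measures exactly this difference.

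**Technical details.** The first two propositions are proved in Appendix A, and the third in Appendix B.

**Proposition 3.1.** The subgroups $\mathrm{SU}(B)$ with $|B|\le11$ generate $\mathrm{SU}_N$. Any family of homomorphisms from these subgroups to a group, compatible with inclusions, extends to $\mathrm{SU}_N$.

**Proposition 3.2.** The inclusions identify the groups $H_2(\mathrm{SU}_N)$, $N\ge21$, with a single group $M$. Permuting the basis labels induces the identity on $M$. The map $g\mapsto g\otimes I_s$ induces multiplication by $s$.

**Proposition 3.3.** The group $M$ is finite. Let $A$ be its $p$-primary part and let $\rho=\dim_{\mathbb F_p}A/pA$.

1. If $p=2$, then $A=0$.
2. If $p$ is odd, then $A$ is isomorphic to the $p$-primary part of $K_2(\mathbb Z[\zeta+\zeta^{-1}])$, and $\rho$ is the dimension of the $(-1)$-eigenspace of complex conjugation on $\mathrm{Cl}(E)/p$.
3. We have $A=0$ if and only if $p$ is regular.

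## 4 Complete Sets of Relations for Multi-Qudit Circuits

**Overview.** We study the subgroup of $\Gamma_n^w$ generated by gates controlled on one value of one wire. Its hidden identities turn out to be the same for every wire and every value, which forces them to be central (Lemma 4.1). Modulo these identities, we can lift every operator supported on a few basis states. Proposition 3.1 then shows that no other identity is missing (Lemma 4.2). What remains is a central extension, which we identify exactly (Theorem 4.3).

**Technical details.** Let $n\ge w\ge w_0$, and let $\Delta\subseteq\Gamma_n^w$ consist of the circuits of determinant one. Then $\Gamma_n^w=\Delta$ if $p=2$, and $\Gamma_n^w=\{\pm1\}\times\Delta$ if $p$ is odd. In both cases $D(n,w)$ is the kernel of the surjection $\Delta\to\mathrm{SU}_{p^n}$.

For a set $I$ of wires with $c\le|I|\le w$, let $\Sigma_I$ be the group $\mathrm{SU}_{p^{|I|}}$ acting on $I$. Each of its elements has a circuit on $I$, and any two such circuits form a rule of width at most $w$. So $\Sigma_I$ is a subgroup of $\Delta$, compatibly with enlarging $I$.

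Call $\det(g)\,g$ the *normalization* of a placed gate $g$, where the determinant is taken on $n$ wires. It lies in every $\Sigma_I$ such that $I$ contains the wires of $g$. Hence the groups $\Sigma_J$ with $|J|=c$ generate $\Delta$, and those with $J\subseteq I$ generate $\Sigma_I$. In particular, $\Delta$ is perfect.

Let $c\le|J|<w$, $i\notin J$, $a\in\mathbb Z/p$ and $g\in\Sigma_J$. We write $\Lambda_i^a(g)\in\Sigma_{J\cup\{i\}}$ for $g$ controlled on wire $i$ having value $a$. Since $w\ge2c+1$, the following hold in $\Delta$ whenever $g$ and $h$ each act on $c$ wires other than $i$:
$$g=\prod_{a}\Lambda_i^a(g),\qquad [\Lambda_i^a(g),\Lambda_i^b(h)]=1\quad(a\ne b).\tag{1}$$

Let $P_i^a\subseteq\Delta$ be generated by the groups $\Lambda_i^a(\Sigma_J)$ with $|J|=c$. It is perfect, and it contains $\Lambda_i^a(\Sigma_J)$ whenever $c\le|J|<w$. It maps onto $\mathrm{SU}(\{x:x_i=a\})$, with a kernel that we call $Z_i^a$. By (1), the groups $P_i^a$ together generate $\Delta$, and $P_i^a$ commutes with $P_i^b$ for $a\ne b$.

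**Lemma 4.1.** Let $n>w$, and suppose that $D(n-1,w)$ is central in $\Gamma_{n-1}^w$. Then all the groups $Z_i^a$ are equal to one central subgroup $Z$ of $\Delta$.

*Proof.* We first show that $Z_i^a$ is central in $P_i^a$. Write $z\in Z_i^a$ as $\Lambda_i^a(u)$, where $u$ is a word in elements of the groups $\Sigma_J$ with $|J|=c$ and $i\notin J$, and the control is added letter by letter. The matrix of $u$ is the identity, so $u$ represents an element of $D(n-1,w)$. By hypothesis, $[u,g]=1$ for every $g$ in one of these groups $\Sigma_J$. Equation (1) gives
$$1=[u,g]=\prod_b\Lambda_i^b([u,g]).$$
The factor with $b=a$ is $[z,\Lambda_i^a(g)]$. It lies in $\prod_{b\ne a}P_i^b$, and so commutes with $P_i^a$. Thus $z$ is central modulo the centre of $P_i^a$, and $h\mapsto[z,h]$ is a homomorphism from $P_i^a$ to its centre. It is trivial because $P_i^a$ is perfect.

Now let $j\ne i$ and $b\in\mathbb Z/p$. Let $P'\subseteq P_i^a\cap P_j^b$ be generated by the doubly controlled groups $\Lambda_i^a\Lambda_j^b(\Sigma_J)$ with $|J|=c$. It is a central extension of $\mathrm{SU}(\{x:x_i=a,\ x_j=b\})$. Since $p^{n-2}\ge21$, Proposition 3.2 shows that
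$$H_2\big(\mathrm{SU}(\{x:x_i=a,\ x_j=b\})\big)\longrightarrow H_2\big(\mathrm{SU}(\{x:x_i=a\})\big)$$
is onto. The group on the right maps onto $Z_i^a$ by (E1). Naturality of the transgression gives $Z_i^a\subseteq P'$, and hence $Z_i^a\subseteq Z_j^b$.

By symmetry, all the kernels coincide. Their common value commutes with every $P_i^a$, and these generate $\Delta$. ∎

**Lemma 4.2.** Under the hypotheses of Lemma 4.1, $D(n,w)=Z$.

*Proof.* We construct an inverse of $\Delta/Z\to\mathrm{SU}_{p^n}$. Let $I_0$ be the set of the first $t$ wires. Call a set $I\supseteq I_0$ of $t+c$ wires *standard*. Any $c$ wires lie in a standard set, so the groups $\Sigma_I$ with $I$ standard generate $\Delta$.

For $C\subseteq(\mathbb Z/p)^t$, let $\Omega_C$ be the set of $n$-digit labels whose first $t$ digits lie in $C$. Let $Q_C\subseteq\Delta/Z$ be generated by those elements of the groups $\Sigma_I$, with $I$ standard, whose matrices lie in $\mathrm{SU}(\Omega_C)$. Then $Q_C\subseteq Q_{C'}$ for $C\subseteq C'$. An even permutation $\pi$ of $(\mathbb Z/p)^t$ lies in $\Sigma_{I_0}$ and conjugates $Q_C$ to $Q_{\pi(C)}$. This has two consequences.

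(a) *If $|C|\le p^{t-1}$, then $Q_C\to\mathrm{SU}(\Omega_C)$ is injective.* After conjugating, we may assume that $C\subseteq\{x:x_1=0\}$. Then $Q_C\subseteq P_1^0/Z$, which maps injectively to matrices.

(b) *If $|C|=p^{t-2}$, then $Q_C\to\mathrm{SU}(\Omega_C)$ is bijective.* After conjugating, we may assume that $C=\{x:x_1=x_2=0\}$. Then $Q_C$ contains every $\Lambda_1^0\Lambda_2^0(\Sigma_J)$ with $|J|=c$, and the matrices of these groups generate $\mathrm{SU}(\Omega_C)$.

Let $B$ be a set of at most $11$ labels. Choose $C$ with $|C|=p^{t-2}$ and $B\subseteq\Omega_C$, and define $f_B:\mathrm{SU}(B)\to\Delta/Z$ by inverting the map in (b). Two choices $C$ and $C'$ give the same map, by (a) applied to $C\cup C'$. So the maps $f_B$ are compatible. By Proposition 3.1, they extend to a homomorphism $f:\mathrm{SU}_{p^n}\to\Delta/Z$, which is a section of the projection.

It remains to see that $f$ is onto. If $|C|=p^{t-2}$, then $f$ agrees with the inverse of (b) on generators of $\mathrm{SU}(\Omega_C)$, so its image contains $Q_C$. For standard $I$, the group $\Sigma_I$ is generated by operators that move at most $11$ basis states of the register $I$. Each of these lies in such a $Q_C$. Hence $f$ is onto. ∎

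**Theorem 4.3.** For all $n\ge w\ge w_0$, the group $D(n,w)$ is central in $\Gamma_n^w$, and the transgression induces an isomorphism
$$A/p^{\,n-w}A\;\cong\;D(n,w).$$
Under these isomorphisms, relabelling the wires acts trivially, and adding an idle wire acts as multiplication by $p$.

*Proof.* The group $D(w,w)$ is trivial, so centrality follows by induction from Lemmas 4.1 and 4.2. By (E1), the transgression $\tau:M\to D(n,w)$ is onto. For $|I|=w$, the extension $\Delta\to\mathrm{SU}_{p^n}$ splits over $\Sigma_I$. So $\tau$ kills the image of $H_2(\Sigma_I)$, which is $p^{n-w}M$ by Proposition 3.2.

To see that it kills nothing else, let $\widetilde S\to\mathrm{SU}_{p^n}$ be a central extension whose transgression is the projection $M\to M/p^{n-w}M$. By (E2), it has a unique splitting $s_I$ over each $\Sigma_I$ with $|I|=w$. If $|I\cap I'|=w-1$, then $s_I$ and $s_{I'}$ agree on the perfect group $\Sigma_{I\cap I'}$.

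Any two $w$-element sets containing the wires of a given gate are joined by a chain of such sets, changing one wire at a time. So the normalization of each placed gate has a well-defined lift to $\widetilde S$. These lifts satisfy every rule of width at most $w$, because a single $s_I$ computes all the lifts occurring in that rule.

We obtain a homomorphism $\Delta\to\widetilde S$ over $\mathrm{SU}_{p^n}$. By naturality, the projection $M\to M/p^{n-w}M$ factors through $\tau$. Hence $\ker\tau=p^{n-w}M$. Since $M$ is finite, $M/p^{n-w}M=A/p^{n-w}A$. The last assertion follows from naturality and Proposition 3.2. ∎

For $n\ge n_*$, the group $G_n$ contains the $S$-arithmetic group $\mathrm{SU}_{p^n}$ with finite index. Every $S$-arithmetic subgroup of a semisimple group over a number field is finitely presented [6]. So $G_n$ has a finite presentation whose generators are the placed gates. Let $\mathcal R_0$ be the union of the relations of such presentations for $n_*\le n\le w_0$. This is a finite set of rules of width at most $w_0$.

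**Theorem 4.4.** Consider any gate set that is full over $R$, such as those of Theorem 2.2. It has a finite complete rule set if and only if $p$ is regular. More precisely:

1. If $p$ is regular, then $\mathcal R_0$ is complete.
2. If $p$ is irregular, then $\rho\ge1$, and every complete rule set contains at least $\rho$ rules of width exactly $n$ for each $n>w_0$. Adding $\rho$ suitable rules of each such width to $\mathcal R_0$ gives a complete set.
3. Let $p^e$ be the exponent of $A$. Any two circuits on $n\ge n_*$ wires with the same matrix are connected by $\mathcal R_0$ after $e$ idle wires are added.

*Proof.* By construction, $\mathcal R_0$ proves all identities on $n$ wires for $n_*\le n\le w_0$, and it presents $\Gamma_n^{w_0}$ for $n\ge w_0$. By Theorem 4.3, the map $D(n,w_0)\to D(n+e,w_0)$ is zero. This proves part 3. Part 1 is the case $e=0$, by Proposition 3.3.

For part 2, let $n>w_0$. Rules of width greater than $n$ cannot be applied on $n$ wires, and rules of width less than $n$ already hold in $\Gamma_n^{n-1}$. So the rules of width $n$ in a complete set must normally generate
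$$D(n,n-1)\cong(\mathbb Z/p)^\rho.$$
This group is central, and all placements of one rule give the same element of it. Hence at least $\rho$ rules are needed, and $\rho\geq1$ by Proposition 3.3. Conversely, if all identities on $n-1$ wires are derivable, then $\rho$ rules representing a basis of $D(n,n-1)$ yield all identities on $n$ wires. ∎

**Remark 4.5.** Widths below $n_*$ require only that the finitely many groups $G_n$ with $n<n_*$ be finitely presented. For qubit and qutrit Clifford+T, this follows from the single-wire normal forms [20, 16]. For Clifford+Toffoli with $p\ge5$, these are finite Clifford groups. For these gate sets, Theorem 4.4 therefore holds at every width, after finitely many rules are added to $\mathcal R_0$.

## 5 Conclusion

Clifford circuits have finite complete rule sets in every prime dimension. After the $T$ gate is added, this remains true on three or more wires exactly at the regular primes. At the irregular primes, the obstruction is a finite central group, and a bounded number of idle wires removes it. Whether finite rule sets exist in infinitely many prime dimensions is thus equivalent to the open problem of whether there are infinitely many regular primes.

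Our set $\mathcal R_0$ comes from a general finiteness theorem and is not written out. It remains to find short, natural rules in the spirit of [19], and to determine the least possible width. We have also not settled widths below $n_*$ outside the cases of Remark 4.5. Finally, it would be interesting to write the missing identity in dimension $37$ as an explicit circuit.

## A Complementary Proofs

### A.1 Hermitian Lattices

A tuple of vectors in a free $R$-module is *primitive* if it is a basis of a direct summand. Conditions on positivity or signature are imposed under every complex embedding of $E$. We often use that $R$ is dense in $E\otimes\mathbb R\cong\mathbb C^r$ and contains the arbitrarily small units $p^{-j}$. Since $R$ is a Dedekind domain, stably free $R$-modules are free.

Below, $v$ ranges over the finite places of $F$ not above $p$, and a subscript $v$ denotes completion. We use two known results.

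- *Strong approximation* [21, Theorem 7.12]. If $W$ is a nondegenerate Hermitian space over $E$ of dimension at least $3$, then $\mathrm{SU}(W)$ is dense in the restricted product of the groups $\mathrm{SU}(W_v)$. The theorem applies because $W$ is isotropic at the place above $p$.
- *Witt extension* [15]. An isometry between direct summands of a unimodular Hermitian $R_v$-module extends to the whole module. The theorem applies because $R_v$ is semiperfect, and because Hermitian and quadratic forms agree when $\theta+\bar\theta=1$.

**Lemma A.1.** Give $V=R^N$ a diagonal Hermitian form with entries $\pm1$. Let $x$ be a tuple of $l\ge1$ vectors, with $N\ge2l+2$.

1. If the form is positive, some unit vector of $V$ is orthogonal to $x$.
2. If $x$ and $y$ are primitive and have the same Gram matrix, of nonzero determinant, then $y=gx$ for some $g\in\mathrm{SU}(V)$.

*Proof.* The module $L=x^\perp$ is a direct summand whose rank is greater than $N/2$ and at least $3$. Put $W=L\otimes E$. The form on $V$ is nondegenerate modulo $v$, so it cannot vanish identically on $L$ modulo $v$. As $E/F$ is unramified at $v$, the trace form is nondegenerate modulo $v$, and every unit of $F_v$ is the norm of a unit of $R_v$. The first fact gives a vector of $L_v$ whose norm is a unit. The second lets us rescale it to a vector $u_v$ of norm one.

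For part 1, the Hasse–Minkowski theorem gives $u\in W$ of norm one. It lies in $L_v$ for almost all $v$. At each remaining place, some element of $\mathrm{SU}(W_v)$ sends $u$ to $u_v$. By strong approximation, there is $h\in\mathrm{SU}(W)$ with $hu\in L_v$ for all $v$. Then $hu\in L$.

For part 2, Witt's theorem over $E$ gives an isometry $g_0$ of $V\otimes E$ with $g_0x=y$. Adjusting it on $W$, we may assume that $\det g_0=1$. Witt extension gives isometries $g_v$ of $V_v$ with $g_vx=y$. Adjusting them on the line through $u_v$, we may assume that $\det g_v=1$.

So the open set $\{h\in\mathrm{SU}(W_v):g_0h\in\mathrm{SU}(V_v)\}$ contains $g_0^{-1}g_v$. For almost all $v$ it equals $\mathrm{SU}(L_v)$. Strong approximation gives $h\in\mathrm{SU}(W)$ in all of these sets, and we take $g=g_0h$. ∎

For $m\ge0$, let $V_m$ be the free $R$-module with orthogonal basis $f_1,\dots,f_m,e_1,e_2,\dots$, where the $f_i$ have norm $-1$ and the $e_i$ have norm $1$.

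**Lemma A.2.** Every $l\times l$ Hermitian matrix $B$ over $R$ of signature $(l-m,m)$ is the Gram matrix of a primitive tuple in $V_m$.

*Proof.* By density, there are an $m\times l$ matrix $Y$ over $R$ and a unit $\varepsilon=p^{-j}$ such that $C=B+Y^\dagger Y-\varepsilon^2I$ is positive definite.

Consider the matrices $z^\dagger z$ for row vectors $z\in R^l$. Writing $C=\theta C+(\theta C)^\dagger$ and polarizing shows that $C$ is an integer combination of them. Their real convex cone is dense in the positive semidefinite cone, so it contains every positive definite matrix. Apply this to $C$ minus a small positive multiple of the sum of the matrices just used. We obtain finitely many $z_i$ such that
$$C=\sum_i\lambda_i\,z_i^\dagger z_i$$
has both an integer solution and a real solution with all $\lambda_i>0$.

This is a rational linear system with an integer solution, so its solutions over $\mathbb Z[1/p]$ are dense in its real solutions. We may therefore take all $\lambda_i$ positive and in $\mathbb Z[1/p]$. Such numbers are sums of squares in $\mathbb Z[1/p]$, so $C=X^\dagger X$ for a matrix $X$ over $R$.

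Stack $Y$, $\varepsilon I$ and $X$, with $Y$ in the negative coordinates. The columns have Gram matrix $B$. They are primitive because the block $\varepsilon I$ is invertible. ∎

We also need the spectral sequence of an action [7, Chapter VII]. Let a group $G$ act on a simplicial complex $X$. We use ordered chains, which are spanned by tuples of vertices lying in a common simplex. Let $Y$ be the semi-simplicial set of orbits of such tuples, and let $G_\sigma$ be the pointwise stabilizer of a tuple $\sigma$. Then
$$E^1_{a,b}=\bigoplus_{[\sigma]\in Y_a}H_b(G_\sigma)\ \Longrightarrow\ H^G_{a+b}(X).\tag{2}$$
The $b$-th row of $E^2$ is the homology of $Y$ with coefficients in the system $H_b(G_\sigma)$. The same holds when $X$ is a semi-simplicial set.

### A.2 Proofs of Propositions 3.1 and 3.2

*Proof of Proposition 3.1.* There is nothing to prove for $N\le11$, so let $N\ge12$. Let $U_i\subseteq\mathrm{SU}_N$ be the stabilizer of $e_i$. By [1, Theorem 2.4], $\mathrm{SU}_N$ is the free product of the $U_i$ amalgamated along their pairwise intersections, provided that the nerve of its covering by the cosets $gU_i$ is connected and simply connected.

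By Lemma A.1(2), the vertices of the nerve are the pairs $(u,i)$ with $u$ a unit vector. Two or three vertices span a simplex exactly when their indices are distinct and their vectors are orthogonal. By Lemma A.1(1), any five vertices have a common neighbour. So the graph is connected and has diameter at most two. Every loop is therefore a product of conjugates of loops of length at most five, and each of those can be coned off.

Thus homomorphisms on the $U_i$ that agree on intersections extend uniquely to $\mathrm{SU}_N$. Both $U_i$ and $U_i\cap U_j$ are coordinate subgroups on fewer labels, so the proposition follows by induction on $N$. ∎

*Proof of Proposition 3.2.* Let $N\ge22$, and let $X$ be the semi-simplicial set of ordered orthonormal tuples in $R^N$. We construct a contraction $h$ of its augmented chain complex through degree $2$. Put $h(\emptyset)=(e_1)$. For a simplex $\sigma$ of dimension $0$, $1$ or $2$, the cycle $\sigma-h\partial\sigma$ involves at most $2$, $5$ or $10$ vectors, respectively. Lemma A.1(1) gives a unit vector orthogonal to all of them. Let $h(\sigma)$ be the cone on the cycle from that vector.

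Hence (2) computes $H_i(\mathrm{SU}_N)$ for $i\le2$. By Lemma A.1(2), $E^1_{a,b}=H_b(\mathrm{SU}_{N-a-1})$ for $a\le4$. We inspect the first three rows.

- In row $0$, the differentials are alternately zero and the identity. So $E^2_{a,0}=0$ for $1\le a\le3$.
- Row $1$ vanishes for $a\le4$, because the stabilizers are perfect.
- In row $2$, the map $E^1_{1,2}\to E^1_{0,2}$ is zero. Indeed, an element of $\mathrm{SU}(\{1,2\})$ sends $e_2$ to $e_1$ and commutes with the stabilizer of $(e_1,e_2)$.

Therefore $H_2(\mathrm{SU}_{N-1})\to H_2(\mathrm{SU}_N)$ is an isomorphism.

After one coordinate is added, a permutation of the labels becomes conjugation by a matrix of determinant one. So it acts trivially on $M$. Finally, $g\mapsto g\otimes I_s$ is the diagonal map to $(\mathrm{SU}_N)^s$ followed by a block inclusion. Since $\mathrm{SU}_N$ is perfect, the Künneth formula gives $H_2((\mathrm{SU}_N)^s)=M^s$. The two maps induce the diagonal and the sum. ∎

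## B Computing the Schur Multiplier

Let $\mathrm{SU}_\infty=\bigcup_N\mathrm{SU}_N$. This group is perfect, and $H_2(\mathrm{SU}_\infty)=M$. Fix $m\ge1$ and put $V=V_m$. Let $G=\mathrm{SU}(V)$ be the union of the special unitary groups of the finite coordinate submodules of $V$.

A *frame* is a primitive $l$-tuple in $V$ whose Gram matrix has signature $(l-m,m)$. Its orthogonal complement is positive definite, so every primitive extension of a frame is a frame. Lemmas A.1(2) and A.2 give the following.

> $(*)$ Taking Gram matrices is a bijection from $G$-orbits of frames of length $l$ to Hermitian matrices over $R$ of signature $(l-m,m)$.

The frame $f=(f_1,\dots,f_m)$ has stabilizer $\mathrm{SU}_\infty$. We will use several times that a nonempty complex is contractible if each of its finite subcomplexes can be coned off inside it.

### B.1 Stabilizers of Frames

**Lemma B.1.** If $\sigma$ and $\tau$ are frames and the span of $\tau$ contains $\sigma$, then $G_\tau\to G_\sigma$ is an isomorphism on homology.

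*Proof.* We use induction on the degree $d$, for all pairs of frames at once. The case $d=0$ is clear.

*Surjectivity.* Stabilizers depend only on spans, and $\sigma$ extends to a basis of the span of $\tau$. So we may assume that $\tau=(\sigma,x)$. Let $X$ be the following complex. Its vertices are the $x'$ for which $(\sigma,x')$ is a frame with the same Gram matrix as $\tau$. Its simplices are the sets $\{x_0,\dots,x_a\}$ for which $(\sigma,x_0,\dots,x_a)$ is primitive. By $(*)$, the group $G_\sigma$ is transitive on vertices.

The complex $X$ is contractible. To see this, subtract $\varepsilon^2$ from the last diagonal entry of the Gram matrix of $\tau$, with $\varepsilon=p^{-j}$ small. By $(*)$, the result is the Gram matrix of a frame $(\sigma,y)$. Given a finite subcomplex, choose a coordinate $e_i$ not used by it, by $\sigma$ or by $y$. Then $y+\varepsilon e_i$ is a cone vertex for that subcomplex.

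The orbit complex $Y$ is also contractible. By $(*)$, its simplices are described by Gram matrices. The signature condition says that the projections of the distinct $x_i$ to $\sigma^\perp\otimes E$ have a positive definite Gram matrix. All vertices have the same projection to the $E$-span of $\sigma$; let $\beta$ be its norm. Given a finite subcomplex of $Y$, extend each Gram matrix by a new vertex $y$, with $\langle y,x_i\rangle=\beta'$ for one fixed $\beta'\in R$. If $\beta'$ is close enough to $\beta$, the projection of $y$ is nearly orthogonal to the other projections. The signature condition then holds, and we obtain a cone.

By induction, the coefficient systems in the rows $b<d$ of (2) are constant, with value $H_b(G_\sigma)$. So $E^2_{a,b}=0$ for $a>0$ and $b<d$. Hence $E^1_{0,d}=H_d(G_\tau)$ maps onto $H_d(G_\sigma)$.

*Injectivity.* Choose $\nu=(f_1,\dots,f_m,e_1,\dots,e_N)$ whose span $V'$ contains $\tau$. Write
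$$L=\sigma^\perp=L_0\perp\langle e_{N+1},e_{N+2},\dots\rangle.$$
The module $L_0$ is stably free, hence free, and it is positive definite. By Lemma A.2 with $m=0$, it embeds isometrically in some standard positive lattice $R^{N'}$. So $L$ embeds in $U=R^{N'}\perp\langle e_{N+1},e_{N+2},\dots\rangle$.

Let $g\in G_\sigma$. Extend its action on $L\otimes E$ to $U\otimes E$ by the identity on the orthogonal complement. We claim that the extension preserves $U$. Since $L_0$ is a direct summand of the unimodular lattice $V'$, every linear functional on $L_0$ is represented by a vector of $V'$. So every $u\in U$ has the same projection to $L\otimes E$ as some $u'\in V$. Then $gu-u=gu'-u'\in L$, which proves the claim.

We obtain a homomorphism $G_\sigma\to\mathrm{SU}(U)\cong\mathrm{SU}_\infty$. Its restriction to $G_\nu\cong\mathrm{SU}_\infty$ is a shift of coordinates. On each finite-rank subgroup, a shift is conjugate to the inclusion, so it is an isomorphism on homology. Hence $H_d(G_\nu)\to H_d(G_\sigma)$ is injective, and it is bijective by the first part. The same holds with $\tau$ in place of $\sigma$, which completes the induction. ∎

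### B.2 From Definite to Hyperbolic Forms

For $m$-tuples $u$ and $u'$, write $\langle u,u'\rangle$ for the $m\times m$ matrix of inner products. Let $\Phi$ be the space of $m$-tuples $u$ in $V\otimes\mathbb R$ with $\langle u,u\rangle$ negative definite. We give it the topology of the union of its finite-dimensional pieces. Shrinking the positive coordinates to zero retracts $\Phi$ onto $\mathrm{GL}_m(\mathbb C)^r$. So $\Phi$ is connected, $\pi_1\Phi=\mathbb Z^r$ and $\pi_2\Phi=0$.

Define a simplicial complex $\mathcal X$ as follows. A set $\{u_0,\dots,u_a\}\subset V^m\cap\Phi$ is a simplex if the concatenation of the $u_i$ is primitive and, under every embedding of $E$,
$$\Big\langle\sum_iu_i\xi_i,\ \sum_iu_i\xi_i\Big\rangle>0\quad\text{whenever the }\xi_i\in\mathbb C^m\text{ are not all zero and }\sum_i\xi_i=0.\tag{3}$$
The Gram matrix then has a positive subspace of dimension $am$ and a negative subspace of dimension $m$. So the concatenation is a frame.

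**Lemma B.2.** The inclusion of the vertex $f$ induces an isomorphism $H_*(\mathrm{SU}_\infty)\cong H_*^G(\mathcal X)$.

*Proof.* By $(*)$, the simplices of the orbit complex are described by Gram matrices that have negative definite diagonal blocks and satisfy (3). Given finitely many of them, adjoin to each a vertex $y$ with $\langle y,y\rangle=-I$ and $\langle y,u_i\rangle=-\lambda I$, for one integer $\lambda$. For $z=\sum_iu_i\xi_i$ and $s=\sum_i\xi_i$, we have
$$\langle z-ys,\ z-ys\rangle=\langle z,z\rangle+(2\lambda-1)|s|^2.$$
The first term is positive definite on the subspace $s=0$. So the sum is positive definite in $(\xi_i)$ for large $\lambda$, which is condition (3) for the extended matrix. Thus the orbit complex is contractible.

By Lemma B.1, the coefficient systems in (2) are locally constant, hence constant. The spectral sequence collapses to the homology of $G_f=\mathrm{SU}_\infty$. ∎

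For a convex combination $u=\sum_it_iu_i$ of the vertices of a simplex,
$$\langle u,u\rangle=\sum_it_i\langle u_i,u_i\rangle-\sum_{i<j}t_it_j\langle u_i-u_j,\ u_i-u_j\rangle,$$
which is negative definite by (3). Taking convex combinations therefore defines a $G$-equivariant map $\alpha:|\mathcal X|\to\Phi$.

**Lemma B.3.** The map $\alpha$ is a weak homotopy equivalence.

*Proof.* Let $K$ be a triangulated disc with boundary $\partial K$. Let $g:\partial K\to\mathcal X$ be simplicial, and let $h:K\to\Phi$ be a continuous extension of $\alpha g$. By simplicial approximation, it suffices to extend $g$ over the disc so that $\alpha g$ is homotopic to $h$ relative to the boundary.

The image of $h$ is compact and uses finitely many coordinates. Choose $\delta=p^{-j}$ so that $\langle u,u\rangle+\delta^2I$ is negative definite on this image. Next choose a fine subdivision $K'$ of $K$. Attach a collar to it, triangulated with $\partial K'$ at the inner end and the original $\partial K$ at the outer end. We arrange that each simplex of the collar lies linearly in a prism $s\times[0,1]$, with $s$ a simplex of $\partial K$. Extend $h$ over the collar by projection.

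Call a vertex *new* if it is not on the outer end. For each new vertex $\kappa$, let $e^\kappa$ be an $m$-tuple of unused positive basis vectors, disjoint for different $\kappa$. Provisionally set
$$g(\kappa)=h(\kappa)+\delta e^\kappa\in\Phi.$$
We check (3) on each simplex, counting outer vertices with the same image only once. Let $\sum_\kappa\xi_\kappa=0$ with the $\xi_\kappa$ not all zero, and put $z=\sum_\kappa h(\kappa)\xi_\kappa$. The quantity in (3) is
$$\langle z,z\rangle+\delta^2\sum_{\kappa\text{ new}}|\xi_\kappa|^2.\tag{4}$$

In a simplex of $K'$, every vertex is new, and $z=\sum_\kappa(h(\kappa)-h(\kappa_0))\xi_\kappa$ for any vertex $\kappa_0$. If $K'$ is fine enough, the second term of (4) exceeds the absolute value of the first.

In a simplex of the collar over $s$, each $h(\kappa)$ is a convex combination of the vertices of $g(s)$. So $\langle z,z\rangle\ge0$ by (3), and the inequality is strict if $\xi_\kappa=0$ at all new vertices. Hence (4) is positive in both cases.

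These are finitely many open conditions. They persist when, for new $\kappa$, we replace $h(\kappa)$ by a nearby point of $V^m$ on the coordinates used by $h$. Every simplex then has primitive image, because each new vertex has an invertible block $\delta I$ in coordinates of its own. So $g$ is a simplicial map to $\mathcal X$.

Finally, shrinking the terms $\delta e^\kappa$ to zero deforms $\alpha g$ within $\Phi$ to a map uniformly close to $h$. A straight-line homotopy joins that map to $h$. Both homotopies fix the outer boundary. ∎

Let $\mathrm{GW}_i(R)$ denote the Grothendieck–Witt groups of unimodular Hermitian forms over $R$, with complex conjugation as the involution.

**Proposition B.4.** There is an exact sequence
$$0\to M\to\mathrm{GW}_2(R)\to\mathbb Z^r\to0.$$

*Proof.* By Lemmas B.2 and B.3, the Borel construction $\Phi_{hG}$ has the homology of $\mathrm{SU}_\infty$. The fibration $\Phi\to\Phi_{hG}\to BG$ shows that $\pi_2(\Phi_{hG})=0$. It also shows that $\widetilde G=\pi_1(\Phi_{hG})$ is an extension of $G$ by $\mathbb Z^r$. This extension is central, because each element of $G$ acts on $\Phi$ through a connected Lie group $\mathrm{SU}(N,m)^r$.

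By Hopf's theorem, $H_i(\widetilde G)=H_i(\Phi_{hG})$ for $i\le2$. So $\widetilde G$ and $G$ are perfect, and (E1) gives
$$0\to M\to H_2(\mathrm{SU}(V_m))\to\mathbb Z^r\to0.$$
Appending $f_{m+1}$ to each tuple maps this sequence to the one for $m+1$. It induces isomorphisms on the outer terms, so we may pass to the union over $m$.

Since $\theta+\bar\theta=1$, the form $\langle1\rangle\perp\langle-1\rangle$ is hyperbolic, and every unimodular Hermitian form is a summand of a sum of its copies. So $\mathrm{GW}_2(R)$ is the second homology group of the commutator subgroup of the stable hyperbolic unitary group. That subgroup is $\bigcup_m\mathrm{SU}(V_m)$, because this union is perfect and is the kernel of the determinant. ∎

### B.3 Proof of Proposition 3.3

We use the following known results.

- **(K1)** There is a fibre sequence $K(R)_{hC_2}\to\mathrm{GW}(R)\to L(R)$, which splits after inverting $2$ [8, Main Theorem]. The middle term computes the classical Grothendieck–Witt groups [17], and $C_2$ acts on $K(R)$ by the duality $g\mapsto(g^\dagger)^{-1}$. As $\theta+\bar\theta=1$, the quadratic and symmetric versions coincide, and $L_2(R)$ is the Witt group of skew-Hermitian forms.
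- **(K2)** We have $K_0(R)=\mathbb Z\oplus\mathrm{Cl}(E)$ and $K_1(R)=R^\times$. The group $K_2(R)$ is finite, and is the kernel of the tame symbols on $K_2(E)$ at the primes not above $p$ [27].
- **(K3)** There is a natural isomorphism $K_2(R)/p\cong\mathrm{Cl}(E)\otimes\mu_p$. This is Tate's exact sequence [25, Theorem 6.2], since $E$ contains the group $\mu_p$ of $p$-th roots of unity, is totally imaginary, and has a single prime above $p$, which is principal.
- **(K4)** The prime $p$ divides the class number of $E$ if and only if $p$ is irregular. In that case, the minus part of $\mathrm{Cl}(E)/p$ is nonzero. These are theorems of Iwasawa and Kummer, together with the surjectivity of the norm from $\mathrm{Cl}(E)$ to the class group of $\mathbb Q(\mu_p)$ [26, Chapters 5 and 10].

*Step 1: $L_2(R)$ embeds in $\mathbb Z^r$.* Scaling by the unit $\zeta-\bar\zeta$ identifies $L_2(R)$ with the Witt group of Hermitian forms. Consider a unimodular Hermitian form whose $r$ signatures all vanish. Its rank is an even number $2s$.

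The element $(-1)^s\det$ of $F^\times$ is totally positive. It is a local norm at every finite place not above $p$, by unimodularity. By Hilbert reciprocity it is a local norm at the one remaining place, so it is a norm from $E$ by Hasse's theorem. Hermitian forms over $E$ are classified by rank, determinant modulo norms, and signatures [23, Chapter 10]. Hence the form is hyperbolic over $E$. Intersecting a Lagrangian with the lattice gives a Lagrangian over $R$, so the Witt class is zero.

*Step 2: $M$ is finite.* The group $\pi_2(K(R)_{hC_2})$ has a filtration whose quotients are subquotients of
$$H_0(C_2;K_2(R)),\qquad H_1(C_2;K_1(R)),\qquad H_2(C_2;K_0(R)).\tag{5}$$
These are finite by (K2). By (K1) and Step 1, the image of $\pi_2(K(R)_{hC_2})$ in $\mathrm{GW}_2(R)$ is the torsion subgroup, and the quotient is free of rank at most $r$. Proposition B.4 now forces this rank to be $r$, and $M$ to be the torsion subgroup.

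*Step 3: the case $p=2$.* By (K4) and (K3), both $\mathrm{Cl}(E)$ and $K_2(R)$ have odd order. So the first group in (5) has odd order, and the third equals $H_2(C_2;\mathbb Z)=0$. The duality acts on $R^\times$ by $u\mapsto\bar u^{-1}$, so the second group is
$$\{u\in R^\times:u\bar u=1\}\,\big/\,\{v/\bar v:v\in R^\times\}.$$
The numerator is generated by $-\zeta=(1-\zeta)/(1-\bar\zeta)$, so this quotient is trivial. Hence $M$ has odd order, and $A=0$.

*Step 4: the case of odd $p$.* By Step 2 and the splitting in (K1), $A$ is isomorphic to the subgroup of the $p$-primary part of $K_2(R)$ fixed by the duality. On symbols in $K_2(E)$, the duality sends $\{a,b\}$ to $\{\bar a^{-1},\bar b^{-1}\}=\{\bar a,\bar b\}$. So it acts as complex conjugation.

By transfer, the fixed subgroup of $K_2(E)$ agrees with $K_2(F)$ after localizing at $p$. The tame symbols of $F$ and $E$ agree at the primes not above $p$, since those primes are unramified. The tame symbol at the prime above $p$ takes values in $\mathbb F_p^\times$, whose order is prime to $p$. By (K2), $A$ is therefore the $p$-primary part of $K_2(\mathbb Z[\zeta+\zeta^{-1}])$.

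Complex conjugation inverts $\mu_p$, so (K3) gives
$$A/pA\;\cong\;(\mathrm{Cl}(E)\otimes\mu_p)^{+}\;\cong\;(\mathrm{Cl}(E)/p)^{-}.$$
By (K4), this group vanishes exactly when $p$ is regular. Since $2$ is regular, Steps 3 and 4 together prove all three statements. ∎
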